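\documentclass[letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{rem}[1]{\par\medskip\noindent\textbf{#1.}\ }{\hfill$\blacksquare$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sh}{\operatorname{sh}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Three Limit Laws for the Largest Point of Orthogonal Polynomial and Laurent Polynomial Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
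\noindent
Let $\mu$ be an arbitrary positive measure on $\R$ with finite moments, and let $M_n$ denote the largest point of the associated $n$-point orthogonal polynomial (unitary) ensemble. Suppose that $(M_n-b_n)/c_n$ has a continuous limit law, that adding one point has a vanishing effect on the law of $M_n$, and that the normalisation is not trivial. We prove an analogue of the Fisher--Tippett--Gnedenko theorem: the limit is the Tracy--Widom law, a Bessel hard-edge law, or a member of a two-parameter family built from the Macdonald kernel. Every law in this list occurs, and convergence of the largest point forces convergence of the whole extremal process. If the moment problem is determinate and the support is unbounded above, then only the Tracy--Widom law is possible. Corresponding results hold for orthogonal Laurent polynomials and for varying weights $\exp(-\sN V)$ with $V$ merely measurable. The proof extracts a limiting canonical system, shows that the laws of the largest point determine it, and deduces that it is invariant under a one-parameter group of affine maps.

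\medskip
\noindent\textbf{2020 Mathematics Subject Classification.} (Primary) 60B20, 42C05; (Secondary) 60G70, 34A55, 44A60.

\noindent\textbf{Abbreviated Title.} Three Limit Laws for the Largest Point

\noindent\textbf{Key Words.} Airy kernel, canonical systems, extreme values, moment problems, orthogonal Laurent polynomials, Tracy--Widom law
\end{abstract}

\section{Introduction}

Let $\mu$ be a positive Borel measure on $\R$ with infinite support. If the moments $\int x^k\,d\mu$ are finite for $k\geq0$, then $\mu$ solves a \emph{classical moment problem} \cite{Akh}, and it is studied through its orthonormal polynomials. If they are finite for all $k\in\mathbb Z$, then $\mu$ solves a \emph{strong moment problem} \cite{JTW}, and it is studied through the orthonormal Laurent polynomials obtained from the ordered base $1,x^{-1},x,x^{-2},\dots$. In either case, let $\phi_0,\phi_1,\dots$ be the orthonormal sequence, and set $K_n(x,y):=\sum_{k<n}\phi_k(x)\phi_k(y)$.

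The \emph{$n$-point ensemble} is the determinantal process with kernel $K_n$ with respect to $\mu$. Its law is proportional to
\[
\prod_{i<j}(x_i-x_j)^2\prod_{i=1}^n x_i^{-2\kappa}\,d\mu(x_i),
\]
with $\kappa=0$ for polynomials and $\kappa=\lfloor n/2\rfloor$ for Laurent polynomials. For absolutely continuous $\mu$, these are the eigenvalues of a unitarily invariant random matrix. The largest point, $M_n$, has the distribution function
\[
F_n(s)=\det(\I-K_n)_{L^2((s,\infty),\mu)}.
\]

The behaviour of $K_n$ near an edge has been computed for many classes of weights. For $d\mu=e^{-\sN V}dx$, with $V$ real analytic and regular, Airy functions appear at every end-point of the equilibrium support. This was shown by Deift \emph{et al.}\ \cite{DKMVZ} for polynomials, and by McLaughlin, Vartanian and Zhou \cite{MVZ} for Laurent polynomials, in the double-scaling limit $\sN/n=1+o(1)$. Analyticity was relaxed in \cite{MM,LL}. The resulting limit for $M_n$ is the Tracy--Widom law \cite{TW1}. Hard edges lead to Bessel laws \cite{TW2,KV}. Still other limits arise for critical external fields \cite{CIK} and for the log-normal weight \cite{For}.

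These results start from hypotheses on the weight and compute a limit. They do not say which limits are possible, or why the Airy function should be distinguished. For maxima of independent random variables, such questions are answered by the theorem of Fisher, Tippett and Gnedenko \cite{FT,Gn}: there are exactly three types of limit, and they are singled out by a stability property. Deift \cite[Problem~10]{Dei} has asked, in much wider terms, for a characterisation of the Tracy--Widom law in the spirit of the classical limit theorems.

The purpose of this article is to prove a three-types theorem for unitary ensembles, with no hypothesis on the shape or the smoothness of the measure. As in the classical theory, the types correspond to the three one-parameter subgroups of the affine group:
\begin{enumerate}
\item[(I)] translations give the Tracy--Widom law, the analogue of Gumbel's law;
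\item[(II)] dilations away from a point give Macdonald laws, the analogues of Fr\'echet's laws;
\item[(III)] contractions towards a point give Bessel laws, the analogues of Weibull's laws.
\end{enumerate}

The closest earlier work is that of Eichinger, Luki\'c and Woracek \cite{ELW}. For a determinate measure, they classify the regularly varying scaling limits of $K_n$ about a \emph{fixed} point in terms of de~Branges' homogeneous spaces \cite{dB}; in particular, they characterise hard-edge universality. The use of canonical systems for such limits goes back to \cite{Br,ELS}, and limit cycles are studied in \cite{EKLY}. We take the canonical-system viewpoint from these papers. The present problem differs in three respects:
\begin{itemize}
\item the centre of the scaling moves, as it must at a soft edge, so there is no tangent measure to start from;
\item only the law of one point is assumed to converge, so both compactness of the kernels and uniqueness of their limit have to be derived from that law;
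\item the law of $M_{n+1}$ is not a function of the law of $M_n$, so no relation like $F_n=F_1^n$ is available to supply a functional equation.
\end{itemize}
The final step of the proof, which passes from a first-order system to the square of a Hankel operator, is the reverse of a well-known computation of Tracy and Widom \cite{TW1,TW2}; see also Blower \cite{Bl}. The Macdonald kernel was discovered by Olshanski \cite{Ol} in the representation theory of the infinite symmetric group.

The plan of the article is the following. Section~2 collects the finite-$n$ facts and states the results. Section~3 identifies the scaling group and constructs the limiting system. Section~4 proves that this system is unique, and solves it explicitly. Section~5 completes the proofs. The Appendix shows that every Macdonald law is attained.

\section{Ensembles, Canonical Systems, and Summary of Results}

\begin{center}\textsc{Notational Conventions}\end{center}
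\begin{enumerate}
\item[(1)] $\J:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $a\wedge b:=a_1b_2-a_2b_1$, so that $a\wedge\J b=a\cdot b$. For a real matrix $H\geq0$, $|v|_H^2:=\bar v\cdot Hv$.
\item[(2)] Affine maps are increasing. The distribution functions $F$ and $F\circ g$, with $g$ affine, are \emph{of the same type}. For distribution functions, $\|\cdot\|$ is the supremum norm.
\item[(3)] For a continuous distribution function $F$, we write $\cI=(\alpha,\omega):=\{0<F<1\}$ and $\Omega:=\C\setminus(-\infty,\alpha]$. If $\alpha=-\infty$, then $\Omega=\C$.
\item[(4)] $K\preceq K'$ means that $K'-K$ is a positive semi-definite kernel.
\item[(5)] $\mathsf J_\nu$, $\mathsf I_\nu$ and $\mathsf K_\nu$ are the Bessel and modified Bessel functions. Their standard properties \cite{Wat} are used freely.
\end{enumerate}

\subsection{Ensembles: Preliminaries}

An affine change of variable moves the pole of the Laurent polynomials. We therefore define a \emph{chain} to be a measure $\mu$ together with a pole $p\in\R\cup\{\infty\}$ and the nested spaces
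\[
\Lambda_n:=(x-p)^{-\lfloor n/2\rfloor}\mathcal P_{n-1}\subset L^2(\mu)\quad(p\in\R),\qquad \Lambda_n:=\mathcal P_{n-1}\quad(p=\infty).
\]
Here $\mathcal P_{n-1}$ denotes the real polynomials of degree less than $n$, and $\mu(\{p\})=0$. The reproducing kernel of $\Lambda_n$ is $K_n$, and $d\tau_n:=K_n(x,x)\,d\mu$ is the mean density. If $F_n(s)>0$, then the ensemble conditioned on $M_n\leq s$ is the ensemble of the \emph{truncated chain} $(\mu|_{(-\infty,s]},p)$. Its kernel is denoted by $K_n^s$.

\begin{stmt}{Lemma 2.1.1}
The sequence $F_n$ is non-increasing. If $F_n(s)>0$, $s<s'\leq\infty$ and $n\leq n'$, then
\begin{gather}
F_n(s')-F_n(s)\leq\tau_n(s,s']\leq\log F_n(s')-\log F_n(s),\tag{2.1}\\
F_{n'}(s)\leq F_n(s)\exp\bigl(-(\tau_{n'}-\tau_n)(s,\infty)\bigr),\tag{2.2}\\
(1-\tau_n(s,\infty))K_n^s\preceq K_n\preceq K_n^s.\tag{2.3}
\end{gather}
\end{stmt}
\begin{proof}
Monotonicity follows from $K_n\leq K_{n+1}\leq\I$. For $f\in\Lambda_n$, we have $f(x)^2\leq K_n(x,x)\int f^2d\mu$. Hence
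\[
(1-\tau_n(s,\infty))\int f^2d\mu\leq\int_{(-\infty,s]}f^2d\mu\leq\int f^2d\mu,
\]
which gives (2.3). The first inequality in (2.1) is a union bound. For $0\leq T\leq\I$, one has $\det(\I-T)\leq e^{-\tr T}$. Applied to $K_n^{s'}$ on $(s,s']$, this gives the second inequality in (2.1). Applied to $(\I-K_n)^{-1/2}(K_{n'}-K_n)(\I-K_n)^{-1/2}$ on $(s,\infty)$, it gives (2.2).
\end{proof}

\subsection{The Canonical System of a Chain}

Call $u=(A,B)$, real on the real axis, a \emph{representative} of a kernel $K\not\equiv0$ if
\[
(z-w)K(z,w)=u(w)\wedge u(z).
\]
A representative is unique up to a constant matrix in $\mathrm{SL}_2(\R)$. The quotient $m:=B/A$ satisfies
\begin{equation}
K(z,\bar z)=|A(z)|^2\,\Im m(z)/\Im z,\qquad K(x,x)=A(x)^2m'(x).\tag{2.4}
\end{equation}
In this subsection, $p\neq0$.

\begin{stmt}{Lemma 2.2.1}
The kernels $K_n$ have rational representatives $u_n$, one of which may be prescribed, such that
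\[
u_{n+1}(z)=\bigl(\I+\zeta_n(z)\J h_nh_n^{T}\bigr)u_n(z),\qquad h_n\in\R^2,
\]
where $\zeta_n(z)$ is either $z$ or $z/(1-z/p)$.
\end{stmt}
\begin{proof}
Suppose that $\Lambda_n=\chi\mathcal P_{n-1}$ and $\Lambda_{n+1}=\chi\mathcal P_n$ for a rational function $\chi$. Let $q_j$ be the orthonormal polynomials of $\chi^2\mu$, and let $a_n$ be the usual recurrence coefficient. By the Christoffel--Darboux formula, $\chi(q_n,-a_nq_{n-1})$ represents $K_n$, and $\chi(q_n,zq_n-a_nq_{n-1})$ represents $K_{n+1}$. This is the assertion, with $h_n=(1,0)$.

A step which raises the order of the pole $p$ has the same form in the variable $\zeta(z)=z/(1-z/p)$. Since $\zeta(z)-\zeta(w)=(z-w)/((1-z/p)(1-w/p))$, multiplication by $1-z/p$ turns representatives in $\zeta$ into representatives in $z$. Finally, a change of representative by $G$ replaces $h_n$ by $(G^{T})^{-1}h_n$.
\end{proof}

Assign to the $n$th step an interval of length $|h_n|^2$, on which $H:=h_nh_n^T/|h_n|^2$ and $\zeta:=\zeta_n$. As $(\J H)^2=0$, the $u_n$ are values of a solution of the \emph{canonical system}
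\begin{equation}
\partial_\sigma u=\zeta(\sigma,z)\,\J H(\sigma)u,\qquad \tr H=1.\tag{2.5}
\end{equation}
The kernel represented by this solution satisfies
\[
\partial_\sigma K(z,w)=\frac{\zeta(\sigma,z)-\zeta(\sigma,w)}{z-w}\;u(z)\cdot Hu(w).
\]
The \emph{length} between the indices $n<n'$ is $\ell:=\sum_{n\leq k<n'}|h_k|^2$; it depends on the choice of representative. For $|z|\leq|p|/2$, the transfer matrix from $n$ to $n'$ and its inverse have norm at most $e^{2|z|\ell}$.

\begin{stmt}{Lemma 2.2.2}
If $x_1,\dots,x_k$ are distinct points of $[x_0-r,x_0+r]\setminus\{p\}$, and the vectors $u_n(x_j)$ are parallel, then $k\leq1+\frac43\tau_n[x_0-2r,x_0+2r]$.
\end{stmt}
\begin{proof}
The functions $e_j:=K_n(\cdot,x_j)/K_n(x_j,x_j)^{1/2}$ are orthonormal. The products $(x-x_j)e_j(x)$ are multiples $\gamma_jB_0(x)$ of a single function. If $f=\sum c_je_j$ and $\sum c_j\gamma_j=0$, then $(x-x_0)f=\sum c_j(x_j-x_0)e_j$, so that $\int(x-x_0)^2f^2d\mu\leq r^2\int f^2d\mu$. Thus $[x_0-2r,x_0+2r]$ carries at least $3/4$ of the mass of $f^2\mu$. Now sum over $k-1$ orthonormal functions of this kind.
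\end{proof}

The next lemma is a quantitative form of Weyl's alternative.

\begin{stmt}{Lemma 2.2.3}
Let $H\geq0$ and $\tr H=1$ on an interval $\Sigma$. Let $v'=\zeta\J Hv$ and $\tilde v'=\tilde\zeta\J H\tilde v$, where $\zeta,\tilde\zeta$ are measurable and bounded by $R$. Suppose that $|v\wedge\tilde v|\geq1/R$ on $\Sigma$, that $\int_\Sigma(|v|_H^2+|\tilde v|_H^2)\leq R$, and that $|v|,|\tilde v|\leq R$ at one point. Then the length of $\Sigma$ is bounded in terms of $R$.
\end{stmt}
\begin{proof}
Let $e$ be a real unit vector, and set $y:=|e\wedge v|+|e\wedge\tilde v|$ and $q:=|v|_H+|\tilde v|_H$. Expanding $e$ in the basis $v,\tilde v$ gives $|e|_H\leq Ryq$. Hence $|y'|\leq R|e|_Hq\leq R^2q^2y$. By Gronwall's inequality, $y$ is bounded, and so is $\int_\Sigma|e|_H^2$. Sum over two orthogonal vectors $e$.
\end{proof}

\subsection{Summary of Results}

Define the following kernels.
\begin{align*}
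\text{Type I, on }\cI=\R:&\quad L(x,y)=\int_0^\infty\Ai(x+t)\Ai(y+t)\,dt.\\
\text{Type II, on }\cI=(0,\infty):&\quad L(x,y)=\frac{4\theta}{\pi^2}\int_1^\infty\mathsf K_\nu(2\sqrt{\lambda x})\,\mathsf K_\nu(2\sqrt{\lambda y})\,d\lambda.\\
\text{Type III, on }\cI=(-\infty,0):&\quad L(x,y)=\int_0^1\mathsf J_\nu(2\sqrt{\lambda|x|})\,\mathsf J_\nu(2\sqrt{\lambda|y|})\,d\lambda.
\end{align*}
In Type III, $\nu>-1$. In Type II,
\begin{equation}
\nu\in[0,1)\cup i(0,\infty),\qquad\theta>0,\qquad 0\leq\theta+\sin^2(\pi\nu/2)\leq1.\tag{2.6}
\end{equation}
The corresponding laws are $F_L(s):=\det(\I-L)_{L^2(s,\omega)}$, $s\in\cI$. The law of Type I is the Tracy--Widom law.

The main theorem concerns triangular arrays, so that it covers both fixed and varying weights. For each $N$, take a chain with pole $p_N\in\{0,\infty\}$ and laws $F_{N,n}$, integers $n_N^-\leq n_N\leq n_N^+$, and affine maps $g_{N,n}$ for $n_N^-\leq n\leq n_N^+$. Call a continuous distribution function $F$ a \emph{stable limit} of the array if, as $N\to\infty$:
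\begin{enumerate}
\item[(S1)] $\max_n\|F_{N,n}\circ g_{N,n}-F\|\to0$ (the limit is the same for all these $n$);
\item[(S2)] $\max_n\|F_{N,n+1}-F_{N,n}\|\to0$ (one point is negligible);
\item[(S3)] both sequences $g_{N,n_N}^{-1}\circ g_{N,n_N^\pm}$ leave every compact set of affine maps (the edge moves);
\item[(S4)] $|g_{N,n_N}^{-1}(p_N)|\to\infty$ (this is void for polynomials).
\end{enumerate}

\begin{stmt}{Theorem 2.3.1}
Every stable limit $F$ is of the type of $F_L$, for a kernel $L$ of Type I, II or III. Normalise so that $F=F_L$. Then, for all $k$ and all $s>\alpha$, the $k$-point correlation measure of the $n_N$-point ensemble, pulled back by $g_{N,n_N}$, converges weakly on $(s,\infty)^k$ to that of the determinantal process with kernel $L$. If all the maps $g_{N,n_N}^{-1}\circ g_{N,n}$ are translations, then $L$ is of Type I.
\end{stmt}

\begin{stmt}{Theorem 2.3.2}
Let $\mu$ be a fixed measure with infinite support and finite moments, and consider its polynomial ensembles. Suppose that $F_n(b_n+c_ns)\to F(s)$, where $c_n>0$ and $F$ is a continuous distribution function, and that $\|F_{n+1}-F_n\|\to0$. Then one of the following holds:
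\begin{enumerate}
\item[(0)] $M_n$ converges in law without normalisation, and the moment problem is indeterminate;
\item[(I)] $F$ is of the Tracy--Widom type;
\item[(II)] $F$ is of Type II, and the moment problem is indeterminate;
\item[(III)] $F$ is of Type III, and the support of $\mu$ is bounded above.
\end{enumerate}
Conversely, every law of Type I, II or III is such a limit for some $\mu$.

For Laurent ensembles, under the same hypotheses together with $|b_n|/c_n\to\infty$, either (I) or (III) holds.
\end{stmt}

\begin{stmt}{Corollary 2.3.1}
In Theorem 2.3.2, if $\mu$ is determinate and its support is unbounded above, then $F$ is of the Tracy--Widom type, and the rescaled extreme points converge to the Airy point process.
\end{stmt}

The last result concerns the double-scaling limit of \cite{MVZ}. Neither an equilibrium measure nor the exponent $2/3$ enters its hypotheses.

\begin{stmt}{Theorem 2.3.3}
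Let $V\colon\R\to\R$ be measurable, and suppose that the measures $e^{-\sN V}dx$ have finite moments (finite strong moments, in the Laurent case). Let $M_{\sN,n}$ be the largest point of the corresponding ensemble. Let $b$ be of class $C^1$ near $r>0$, with $b'(r)\neq0$, and with $b(r)\neq0$ in the Laurent case. Let $c_\sN>0$ satisfy $c_\sN\to0$ and $\sN c_\sN\to\infty$. Suppose that
\[
\bigl(M_{\sN,n}-b(n/\sN)\bigr)/c_\sN
\]
converges to the same continuous law whenever $\sN\to\infty$ and $n/\sN\to r$. Then this law is of the Tracy--Widom type, and the rescaled extreme points converge to the Airy point process.
\end{stmt}

\begin{rem}{Remark 2.3.1}
Like the classical theorem, these results classify limits; they do not assert that a given measure has one. Condition (S2), which is automatic for independent variables with a continuous limit, has to be assumed here. For the log-normal weight, the scale is multiplied by a fixed factor at each step, and a $q$-deformed edge kernel appears \cite{For}. We do not treat limits with atoms, nor Laurent ensembles that are scaled about the pole itself.
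\end{rem}

\section{Compactness, the Scaling Group, and the Limiting System}

Throughout this section, $(\mu_N,p_N)$ is a sequence of chains with $|p_N|\to\infty$. The limit laws $F$ and $F'$ are continuous distribution functions, and $\alpha,\omega,\Omega$ refer to $F$.

\begin{stmt}{Lemma 3.1}
Suppose that $F_{N,n_N}\to F$. Choose $u_{N,n_N}=(A_N,B_N)$ so that $m_N:=B_N/A_N$ satisfies $m_N(i)=i$. Then
\begin{equation}
|u_{N,n_N}(x)|^2\leq(1+x^2)K_{N,n_N}(x,x),\qquad x\in\R\setminus\{p_N\}.\tag{3.1}
\end{equation}
Along a subsequence, there are a set $Z\subset(\alpha,\infty)$ with no accumulation point in $(\alpha,\infty)$, an analytic map $u=(A,B)\colon\Omega\to\C^2\setminus\{0\}$, and a non-atomic measure $\rho$ on $(\alpha,\infty)$, such that, with $\chi_N:=A/A_N$,
\[
\chi_Nu_{N,n_N}\to u\ \text{ locally uniformly on }\Omega\setminus Z,\qquad\chi_N^{-2}\mu_N\to\rho\ \text{ vaguely on }(\alpha,\infty)\setminus Z.
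\]
The kernel $K$ represented by $u$ satisfies $K(z,\bar z)>0$ on $\Omega$. The measures $\tau_{N,n_N}$ converge to $\tau:=K(x,x)\rho$, weakly on each $(s,\infty)$ with $s>\alpha$, and $dF\leq d\tau\leq d\log F$.
\end{stmt}
\begin{proof}
By (2.4), $m_N$ is a rational Herglotz function, so it can be normalised as stated. Thus
\[
m_N(z)=\int\frac{1+yz}{y-z}\,d\eta_N(y),
\]
where $\eta_N$ is a probability measure on $\R\cup\{\infty\}$, carried by the poles. The Cauchy--Schwarz inequality and the identity $(1+xy)^2+(y-x)^2=(1+x^2)(1+y^2)$ give $1+m_N(x)^2\leq(1+x^2)m_N'(x)$. This is (3.1).

By (2.1), a subsequence of $\tau_{N,n_N}$ converges as stated to a measure $\tau$ with $dF\leq d\tau\leq d\log F$. In particular, $\tau$ has no atoms. By Lemma 2.2.2, $m_N$ has a bounded number of poles in each compact subset of $(\alpha,\infty)$. We may therefore assume that these poles converge, to a set $Z$ as stated, and that $\eta_N$ converges weakly.

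Then $m_N\to m$ locally uniformly on $\Omega\setminus Z$, where $m$ is a Herglotz function which is meromorphic in $\Omega$ and real on $(\alpha,\infty)$. Since $m(i)=i$, it is not constant. Hence $m'>0$ on the real axis, and the poles of $m$ are simple. Take for $A$ an analytic function on $\Omega$, real on the real axis, whose zeros are simple and are precisely the poles of $m$. Set $B:=Am$ and $\rho:=\tau/K(x,x)$. The remaining assertions follow from (2.4).
\end{proof}

\begin{stmt}{Lemma 3.2}
In the situation of Lemma 3.1, suppose that $F_{N,n_N'}\to F'$, and that the length between $n_N$ and $n_N'$ is bounded; either index may be the larger. Along a subsequence, the transfer matrices converge locally uniformly to an entire matrix $T$. Let $K'$ be the kernel represented by $Tu$. Then $0\leq K'\leq\I$ on $L^2(\rho)$. For $s>\alpha$, the correlation measures of the $n_N'$-point ensembles converge weakly on $(s,\infty)^k$ to $\det[K'(x_i,x_j)]\,\rho^{\otimes k}$, and
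\[
F'(s)=\det(\I-K')_{L^2((s,\infty),\rho)}.
\]
\end{stmt}
\begin{proof}
The transfer matrices are bounded on bounded sets, so they form a normal family. By (2.5) and (3.1), $\tau_{N,n_N'}\leq C\tau_{N,n_N}$ on each bounded set. Hence small neighbourhoods of $Z$ carry asymptotically little mass. By (2.1), applied to $n_N'$, the same is true of neighbourhoods of $+\infty$. On the remaining compact set, $\chi_N(x)\chi_N(y)K_{N,n_N'}(x,y)\to K'(x,y)$ uniformly and $\chi_N^{-2}\mu_N\to\rho$. Hadamard's inequality now gives the convergence of the correlation measures and of the Fredholm series. The operator bounds pass to the limit on test functions in $C_c((\alpha,\infty)\setminus Z)$.
\end{proof}

\begin{stmt}{Lemma 3.3}
Suppose that $n_N\leq n_N'$, $F_{N,n_N}\to F$, $F_{N,n_N'}\to F'$ and $\|F-F'\|<1$. Then the length between $n_N$ and $n_N'$ is bounded, if the representatives are normalised as in Lemma 3.1 at either index. Moreover, $F$ and $F'$ have the same interval $\cI$.
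\end{stmt}
\begin{proof}
It suffices to argue along subsequences. Primes refer to $F'$. We have $\alpha\leq\alpha'$ and $\omega\leq\omega'$, and $\|F-F'\|<1$ gives $\alpha'<\omega$.

Apply Lemma 3.1 at both indices. Let $A_N^*$ be the first component of the representative normalised at $n_N'$, and put $f_N:=A_N/A_N^*$. On each compact subset of the domain $D:=\Omega'\setminus(Z\cup Z')$, the function $f_N$ is eventually analytic and zero-free. By (2.4), $|f_N(z)|^2$ is comparable there with $K_{N,n_N}(z,\bar z)/K_{N,n_N'}(z,\bar z)$, which is at most $1$. So $\{f_N\}$ is a normal family on $D$.

Since $F(\alpha')<1$, there is a compact interval $\Delta\subset D\cap\R$ with $\tau(\Delta)>0$. As
\[
\tau_{N,n_N}(\Delta)\leq C\,\tau_{N,n_N'}(\Delta)\max_\Delta|f_N|^2,
\]
no limit of $f_N$ vanishes identically. By Hurwitz's theorem, $|f_N(i)|\geq c>0$. That is,
\[
K_{N,n_N'}(i,-i)\leq CK_{N,n_N}(i,-i)=C|A_N(i)|^2.
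\]

Let $v$ be the solution of (2.5) at $z=i$, normalised at $n_N$ and divided by $A_N(i)$. Its initial value is $(1,i)$. We have $|v\wedge\bar v|\geq2$ between the two indices, because $K(i,-i)$ increases with $\sigma$. Also $\int|v|_H^2\,d\sigma\leq C$, by the last display. Lemma 2.2.3, with $\tilde v=\bar v$, bounds the length. The final value of $v$ is then bounded, and $|v\wedge\bar v|\geq2$, so the two normalisations differ by bounded matrices.

Now Lemma 3.2 applies. Since $\rho(\omega,\infty)=0$, it gives $\omega'=\omega$. Suppose that $F'(s)=0$ for some $s>\alpha$. Then $K'g=g$ on $(s,\infty)$, for some $g\neq0$ in $L^2((s,\infty),\rho)$. As $K'\leq\I$, the analytic function $K'g$ vanishes $\rho$-almost everywhere on $(\alpha,s)$. But $\rho$ is non-atomic and $\rho(\alpha,s)>0$. Hence $K'g\equiv0$, a contradiction. Thus $\alpha'=\alpha$.
\end{proof}

\begin{stmt}{Proposition 3.1}
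Let $F$ be a stable limit, and change variables so that $g_{N,n_N}$ is the identity. After an affine change of $F$, one of the following holds:
\[
\text{(I) }\cI=\R,\ g_ts:=s+t;\qquad\text{(II) }\cI=(0,\infty),\ g_ts:=e^ts;\qquad\text{(III) }\cI=(-\infty,0),\ g_ts:=e^{-t}s.
\]
In each case, there are indices $n_N(t)$, non-decreasing in $t\in\R$, with $n_N(0)=n_N$ and $g_{N,n_N(t)}\to g_t$. Consequently,
\begin{equation}
F_{N,n_N(t)}\to F_t:=F\circ g_{-t}.\tag{3.2}
\end{equation}
\end{stmt}
\begin{proof}
By (S4), the poles tend to infinity in the new variable. When $g$ leaves every compact set, $F\circ g^{-1}$ accumulates only at constants and step functions. So $\{g:\|F\circ g^{-1}-F\|\leq1/3\}$ is compact. By (S1), (S2) and the convergence of types, $g_{N,n}^{-1}\circ g_{N,n+1}$ tends to the identity, uniformly in $n$.

Put $k_0:=n_N$, and let $k_{j+1}$ be the first index after $k_j$ with $\|F_{N,k_{j+1}}-F_{N,k_j}\|\geq1/4$. By induction on $j$, the maps $g_{N,n}$, $k_0\leq n\leq k_j$, are bounded as $N\to\infty$, and $k_j\leq n_N^+$ exists for large $N$, by (S3). Apply Lemma 3.3 successively to the pairs $(k_j,n)$, $k_j\leq n\leq k_{j+1}$. It shows that every limit point $g$ of these maps preserves $\cI$. Also $F\circ g^{-1}\leq F$, and $g$ is not the identity when $n=k_1$.

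Hence $\cI$ is unbounded. If $\cI$ is a half-line, move its end-point to $0$; then $g=g_t$ with $t\geq0$. Let $\cI=\R$. If $g$ were not a translation, then $g^{-1}s>s$ on one side of its fixed point. The inequality $F\circ g^{-1}\leq F$ would make $F$ constant on that half-line, which is impossible. So again $g=g_t$ with $t\geq0$.

From $k_j$ to $k_{j+1}$, the parameter $t$ advances in the limit by an amount bounded below. The same argument applies to $n\leq n_N$. Since the steps tend to zero, we may define $n_N(t)$ by the first passage through $t$ of the translation part of $g_{N,n}$ in case (I), and of $\pm\log g_{N,n}'$ in cases (II) and (III).
\end{proof}

Call a family $(F_t)_{t\in\R}$ of continuous distribution functions \emph{admissible} if $F_t(s)$ is continuous in $t$, all the $F_t$ have the same interval $\cI$, and $F_t\to1$ on $\cI$ as $t\to-\infty$. The family in (3.2) is admissible.

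\begin{stmt}{Proposition 3.2}
Suppose that $F_{N,n_N(t)}\to F_t$ for an admissible family, where $n_N(t)$ is non-decreasing in $t$. Along a subsequence, Lemma 3.1 holds at $n_N(0)$, and the conclusions of Lemma 3.2 hold at every $n_N(t)$, with a limit $u_t$ that represents a kernel $K_t$. This \emph{limiting system} has the following properties.
\begin{enumerate}
\item[(L1)] There is a continuous, non-decreasing, real symmetric matrix function $S(t)$ such that
\[
d_tu_t(z)=z\,\J\,dS(t)\,u_t(z),\qquad d_tK_t(z,w)=u_t(z)\cdot dS(t)\,u_t(w).
\]
\item[(L2)] On $(\alpha,\infty)$, we have $K_t(x,x)>0$ and $dF_t\leq K_t(x,x)\,d\rho\leq d\log F_t$. Also $K_t\to0$ as $t\to-\infty$.
\item[(L3)] The density of $dS$ with respect to its trace has determinant zero almost everywhere.
\item[(L4)] Let $f=\sum c_jK_t(\cdot,x_j)$ be a finite real combination, with $x_j\in(\alpha,\infty)\setminus Z$ and $\sum c_ju_t(x_j)=0$. Then
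\[
\int f^2d\rho=\sum c_jf(x_j)\quad\text{if }\alpha=-\infty,\qquad\int xf^2d\rho\geq\sum c_jx_jf(x_j)\quad\text{if }\alpha=0.
\]
\end{enumerate}
\end{stmt}
\begin{proof}
In (2.5), put the origin of $\sigma$ at $n_N(0)$. By Lemma 3.3, the position $\sigma_N(t)$ of $n_N(t)$ is bounded for each $t$. By Helly's theorem and weak-$*$ compactness, we may assume that $\sigma_N(t)\to\sigma(t)$ for all $t$, and that $H_N\to H$ weak-$*$. Since $\zeta\to z$, the transfer matrices converge to those of $\partial_\sigma u=z\J Hu$. Lemma 3.2 therefore applies for all $t$ at once.

\emph{Property (L2).} The inequalities are limits of (2.1). In particular, $K_t\not\equiv0$. So the quotient of the components of $u_t$ is a non-constant Herglotz function, and $K_t(x,x)>0$. As $t\to-\infty$, the kernels $K_t$ decrease to an analytic positive semi-definite kernel. Its diagonal vanishes $\rho$-almost everywhere, because $F_t\to1$. Hence this kernel is zero.

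\emph{Property (L1).} With $S(t):=\int_0^{\sigma(t)}H$, we only need to show that $\sigma(t)$ is continuous. By (2.2), $\int_s^\infty K_t(x,x)\,d\rho$ is continuous in $t$ for $s\in\cI$. On the interval of a jump of $\sigma$, we would therefore have $Hu(x)=0$ almost everywhere, for uncountably many $x$. For each such $x$, the vector $u(x)$ would be constant on that interval and would span $\ker H$. Its direction would thus be independent of $x$, contradicting $K_{t-1}\not\equiv0$.

\emph{Property (L3).} Let $\vartheta(t,x)$ be a continuous argument of $u_t(x)$. It is strictly increasing in $x$. Lemma 2.2.2 passes to the limit, and shows that $\vartheta(t,\cdot)$ increases by $O(1)$ on $[x,3x/2]$ as $x\to\infty$. Thus $\vartheta(t,x)=O(\log x)$. On the other hand, for $t<t'$ and large $x$, the differential equation gives
\[
\vartheta(t',x)-\vartheta(t,x)\geq x\int_{\sigma(t)}^{\sigma(t')}\lambda_{\min}(H)\,d\sigma.
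\]
Hence $\lambda_{\min}(H)=0$ almost everywhere.

\emph{Property (L4).} By adding nodes with zero coefficients, we may assume that the vectors $u_t(x_j)$ span $\R^2$. Write $K_N$ and $u_N$ for the objects with index $n_N(t)$. Choose $c_{j,N}\to c_j$ with $\sum c_{j,N}\chi_N(x_j)u_N(x_j)=0$, and set
\[
f_N:=\sum c_{j,N}\chi_N(x_j)K_N(\cdot,x_j).\qquad\text{Then}\qquad xf_N=\sum c_{j,N}\chi_N(x_j)\,x_jK_N(\cdot,x_j).
\]
By the reproducing property, $\int x^lf_N^2\,d\mu_N\to\sum c_jx_j^lf(x_j)$ for $l=0,1$, and $\int x^2f_N^2\,d\mu_N$ is bounded. Also $f_N^2\leq CK_N(x,x)$, so $f_N^2\mu_N\to f^2\rho$ vaguely on $(\alpha,\infty)$. The bound on the second moment prevents any loss at infinity, for $l=0,1$. This proves the assertion for $\alpha=-\infty$. For $\alpha=0$, note that the region $x\leq\varepsilon$ contributes at most $C\varepsilon$ to $\int xf_N^2\,d\mu_N$.
\end{proof}

\section{The Model Problem: Uniqueness and Explicit Solution}

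In this section, $F_t=F\circ g_{-t}$, with one of the three groups of Proposition 3.1. Consider a limiting system for this family. By (L2), $\rho$ is carried by $\cI$, and it is equivalent there to every $dF_t$. So $\rho$ is quasi-invariant under the group $g_t$, which is simply transitive on $\cI$. Hence $d\rho=w\,dx$, with $w>0$ almost everywhere on $\cI$, and $0<F'(s)<\infty$ for almost every $s\in\cI$. (In this section, $F'$ is the derivative of $F$.) Define
\[
L_t(x,y):=K_t(x,y)\sqrt{w(x)w(y)},\qquad x,y\in\cI.
\]

\begin{stmt}{Lemma 4.1}
Any two limiting systems for the family $(F_t)$, from the same or from different sequences of chains, have the same kernels $L_t$, up to a null set.
\end{stmt}
\begin{proof}
Fix $s\in\cI$ with $0<F'(s)<\infty$. Truncate both sequences of chains at $s$. The laws of the truncated chains converge to the admissible family $F_t^s(x):=F_t(\min\{x,s\})/F_t(s)$. Apply Proposition 3.2 to them, along further subsequences. In Steps 1--3, the letters $u,K,S,\rho$ and $\tilde u,\tilde K,\tilde S,\tilde\rho$ denote the two truncated limiting systems.

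We normalise both systems as follows. First, multiply $u_t$ by the inverse of the transfer matrix at $z=s$. This replaces $z$ by $z-s$ in (L1), and preserves (L3). Next, divide $u_t(z)$ by $K_0(z,z)^{1/2}$ near $s$, changing $\rho$ accordingly, so that $K_0(x,x)=1$. Finally, apply a constant matrix, so that $u_t=(A_t,B_t)$ satisfies $u_t(s)=(1,0)$ and $\partial_zA_0(s)=0$.

\emph{Step 1: the laws determine a $2$-jet.} Put $G_t(\varepsilon):=1-F_t^s(s-\varepsilon)$. Then $G_0(\varepsilon)\sim c\varepsilon$, with $c>0$. By (L2), $\rho(s-\varepsilon,s)=O(\varepsilon)$. On this interval, the $2\times2$ determinants of $K_t$ are $O(\varepsilon^2)$. The Fredholm series and Fischer's inequality therefore give
\[
G_t(\varepsilon)=\int_{s-\varepsilon}^sK_t(x,x)\,d\rho(x)+O(\varepsilon^4).
\]
For $t=0$, this says that $\rho(s-\varepsilon,s)=G_0(\varepsilon)+O(\varepsilon^4)$. Integrating by parts, we may thus replace $\rho$ by $dG_0$ in the integral. The same holds for the second system. So $D(y):=K_t(s-y,s-y)-\tilde K_t(s-y,s-y)$ satisfies
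\[
\int_0^\varepsilon D(y)\,dG_0(y)=O(\varepsilon^4).
\]
Since $D$ is analytic, it follows that $D(y)=O(y^3)$. Hence the first three Taylor coefficients $k_0(t),k_1(t),k_2(t)$ of $K_t(x,x)$ at $x=s$ are the same for the two systems.

\emph{Step 2: the $2$-jet determines $dS$.} Write $A_t=1+a_1(z-s)+a_2(z-s)^2+\cdots$. Then $B_t=k_0(z-s)+\frac12k_1(z-s)^2+\cdots$, and (L1) gives
\begin{gather*}
dk_0=dS_{11},\qquad da_1=-dS_{12},\qquad dk_1=2a_1\,dS_{11}+2k_0\,dS_{12},\\
da_2=-a_1\,dS_{12}-k_0\,dS_{22},\\
dk_2=(a_1^2+2a_2)\,dS_{11}+(k_1+2a_1k_0)\,dS_{12}+k_0^2\,dS_{22}.
\end{gather*}
The first line determines $dS_{11}$. It also gives $dk_1=-2k_0^2\,d(a_1/k_0)$, which determines $a_1$, since $a_1(0)=0$. So $dS_{12}$ is determined.

For $\delta:=a_2-\tilde a_2$, the other two lines give $k_0\,d\delta=2\delta\,dk_0$. Thus $\delta=c_0k_0^2$ for a constant $c_0$, and $dS_{22}-d\tilde S_{22}=-2c_0\,dS_{11}$. Both determinants vanish, by (L3). Moreover $dS_{11}\neq0$, because $k_0$ is positive and tends to zero as $t\to-\infty$. Hence $c_0=0$ and $dS=d\tilde S$.

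\emph{Step 3: $dS$ determines the kernel.} For real $x$ near $s$, the Wronskian $u_t(x)\wedge\tilde u_t(x)$ is now independent of $t$. Suppose that it is not zero. Both solutions are square integrable with respect to $dS$ on $(-\infty,0]$, by (L1) and (L2). Lemma 2.2.3 then shows that $\tr dS$ is finite on $(-\infty,0]$, so both solutions have limits as $t\to-\infty$. But $B_t(x)=(x-s)K_t(x,s)\to0$, and likewise $\tilde B_t(x)\to0$. So the Wronskian is zero after all. Thus $\tilde u_t=\chi u_t$, with a scalar function $\chi$ independent of $t$, and the normalisation gives $\chi=1$.

\emph{Step 4: removal of the truncation.} By Step 3 and analytic continuation, the quantity
\[
Q_t(x,y):=\frac{K_t(x,y)^2}{K_0(x,x)K_0(y,y)},\qquad x,y\in\cI,
\]
is the same for the two truncated systems. It is unaffected by scalar factors, and it is the limit of its finite-$N$ analogue. By (2.1) and (2.3), the truncated $Q_t$ tends to the untruncated $Q_t$ as $s\uparrow\omega$. So the two original systems have the same $Q_t$.

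Normalise these by $K_0(x,x)=\tilde K_0(x,x)=1$ on $\cI$. Then $K_t=\tilde K_t$, since both are analytic and positive on the diagonal. By (L2), $F_t\leq w/\tilde w\leq1/F_t$ almost everywhere. Letting $t\to-\infty$ gives $w=\tilde w$.
\end{proof}

\begin{stmt}{Lemma 4.2}
Let $Df:=\frac{d}{dt}(f\circ g_t)|_{t=0}$. The function $w$ may be taken smooth and positive on $\cI$. The representative $U:=\sqrt w\,u_0$ of $L_0$ satisfies
\begin{equation}
-DU=(\mathsf B+x\,\J hh^T)U,\tag{4.1}
\end{equation}
with a real traceless matrix $\mathsf B$ and a vector $h\neq0$. The function $\phi:=h\cdot U$ satisfies
\begin{equation}
L_t(x,y)=\int_{-t}^\infty g_r'\,\phi(g_rx)\phi(g_ry)\,dr,\qquad D^2\phi=(q_0+q_1x)\phi,\tag{4.2}
\end{equation}
where $q_0=-\det\mathsf B$ and $q_1\neq0$. The quotient $D\phi/\phi$ extends meromorphically to $\Omega$.
\end{stmt}
\begin{proof}
Fix $r$. Pull the chains back by $g_r$, and use the indices $n_N(t+r)$. The limit laws are again $F_t$. By Lemma 4.1,
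\begin{equation}
L_t(x,y)=g_{-t}'\,L_0(g_{-t}x,g_{-t}y)\quad\text{almost everywhere}.\tag{4.3}
\end{equation}
Integrate the diagonal of (4.3) against a non-negative test function of $t$. The right-hand side becomes a smooth positive function of $x$, being a convolution on the group. The left-hand side becomes $w(x)$ times a positive analytic function. So $w$ may be taken smooth and positive, and then (4.3) holds everywhere.

By (4.3), $U\circ g_{-t}$ represents $L_t$. Thus $U(g_{-t}x)=G_t\sqrt{w(x)}\,u_t(x)$, with $G_t\in\mathrm{SL}_2(\R)$. Choose $t_0$ at which $S$ is differentiable and $S'(t_0)$ has rank at most one; this is possible by (L3). Evaluation at two points $x$ shows that $G_t$ is differentiable at $t_0$. Differentiating at $t_0$, and renaming $g_{-t_0}x$ as $x$, we obtain (4.1).

Equation (4.1) gives $\partial_tL_t(x,y)|_{t=0}=\phi(x)\phi(y)$. Together with (4.3) and (L2), this yields the integral in (4.2). In particular, $h\neq0$.

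After a constant change of representative, $h=(1,0)$, and (4.1) reads
\[
D\phi=a\phi+bU_2,\qquad DU_2=(c-x)\phi-aU_2.
\]
Hence $D^2\phi=(a^2+bc-bx)\phi$, and $D\phi/\phi=a+bU_2/U_1$ is meromorphic in $\Omega$. If $b=0$, then $\phi\circ g_r=e^{ar}\phi$. In that case $L_t=e^{\lambda t}L_0$, with $\lambda>0$ by (L2), which contradicts $L_t\leq\I$.
\end{proof}

\begin{stmt}{Lemma 4.3}
Up to an affine change of variable, $L_0$ is a kernel of Type I, II or III, according to the case in Proposition 3.1.
\end{stmt}
\begin{proof}
\emph{Case (I).} After an affine change, $\phi''=\pm x\phi$. By (4.2), $\phi$ is square integrable at $+\infty$. This excludes the lower sign, and makes $\phi$ a multiple of $\Ai$. Thus $L_0=\theta L$, where $\theta>0$ and $L$ is the Airy kernel.

The operator $L$ is an orthogonal projection on $L^2(\R)$. So every $f=\sum c_jL_0(\cdot,x_j)$ satisfies $\int f^2dx=\theta\sum c_jf(x_j)$. With three nodes in $\cI$, we can choose $f\neq0$ with $\sum c_jU(x_j)=0$. Property (L4) then gives $\theta=1$.

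\emph{Case (III).} Put $y=-x$. After a dilation, $(y\partial_y)^2\phi=(q_0\pm y)\phi$. Here $\Omega=\C$, so $R:=y\,\partial_y\phi/\phi$ is meromorphic at $0$. It satisfies $yR'+R^2=q_0\pm y$, which rules out a pole at $0$. Write $R(0)=\nu/2$, a real number. Then $\phi$ is $y^{\nu/2}$ times a function which is analytic and non-zero at $0$.

By (4.2), $L_0(x,x)=\int_0^1\phi(\lambda x)^2d\lambda$ is finite, so $\nu>-1$. The Frobenius recursion shows that $\phi$ is a multiple of $\mathsf I_\nu(2\sqrt y)$ or of $\mathsf J_\nu(2\sqrt y)$. The first grows exponentially, and is excluded by $L_0\leq\I$. Thus $L_0=\theta L$, with $L$ of Type III. By the unitarity of the Hankel transform, $L$ is an orthogonal projection on $L^2(\cI)$. As in Case (I), property (L4) gives $\theta=1$.

\emph{Case (II).} After a dilation, $(x\partial_x)^2\phi=(\nu^2/4\pm x)\phi$, where $\nu\geq0$ or $\nu\in i(0,\infty)$. Again $\phi$ is square integrable at $+\infty$. For the lower sign, the solutions oscillate with amplitude $x^{-1/4}$. So the upper sign holds, and we may take $\phi=\frac{2\sqrt\theta}{\pi}\mathsf K_\nu(2\sqrt x)$ with $\theta>0$. It remains to prove (2.6).

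Letting $t\to\infty$ in $L_t\leq\I$ shows that the operator with kernel $\phi(xy)$ is a contraction on $L^2(0,\infty)$. This excludes $\nu\geq1$, for which $\phi$ is positive and not square integrable at $0$. For the remaining $\nu$, the Mellin transform of $\phi$ is
\[
\hat\phi(z)=\int_0^\infty\phi(x)x^{z-1}dx=\frac{\sqrt\theta}{\pi}\,\Gamma(z+\nu/2)\Gamma(z-\nu/2).
\]
Therefore
\[
\mathfrak m(z):=\hat\phi(z)\hat\phi(1-z)=\frac{\theta}{\sin^2\pi z-\sin^2(\pi\nu/2)}.
\]
By Plancherel's theorem, $\mathfrak m(1/2)\leq1$. This is the upper bound in (2.6).

The lower bound is trivial for real $\nu$, so let $\nu=i\gamma$. Take nodes $x_j\notin Z$ and real $c_j$ such that $C(\xi):=\sum c_jx_j^{i\xi}$ vanishes at $\xi=\pm\gamma/2$. As $t\to\infty$,
\[
U(e^{-t}x)=R_t\bigl(\cos(\tfrac\gamma2\log x),\,\sin(\tfrac\gamma2\log x)\bigr)^T+o(1),
\]
where the matrices $R_t^{\pm1}$ are bounded. After adding two nodes with zero coefficients, we can therefore choose $c_j(t)\to c_j$ with $\sum c_j(t)U(e^{-t}x_j)=0$.

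Put $f_t:=\sum c_j(t)L_t(\cdot,x_j)$. Then $xf_t=\sum c_j(t)x_jL_t(\cdot,x_j)$. Since $L_t\leq\I$, both $f_t$ and $xf_t$ are bounded in $L^2(0,\infty)$. Also $f_t$ converges locally uniformly to
\[
f(x):=\sum c_j\int_0^\infty\phi(\lambda x)\phi(\lambda x_j)\,d\lambda.
\]
So (L4) passes to the limit, and $\int_0^\infty xf^2dx\geq\sum c_jx_jf(x_j)$.

For $0<\Re z<1$, the Mellin transform of $f$ is $\mathfrak m(z)\sum c_jx_j^{z-1}$. By the condition on $C$, this function is analytic for $0<\Re z<2$, and it decays exponentially on vertical lines. Moving the contour of inversion to $\Re z=1$, we can rewrite the last inequality as
\[
\int_\R\mathfrak m(1+i\xi)^2|C(\xi)|^2d\xi\geq\int_\R\mathfrak m(1+i\xi)|C(\xi)|^2d\xi.
\]
Choose $C(\xi)=e^{i\beta\xi}\cos(\pi\xi/\gamma)\cos^k(R\xi/\sqrt k)$, with $\beta$ such that the nodes avoid $Z$. Let $k\to\infty$, so that the last factor tends to $e^{-R^2\xi^2/2}$, and then let $R\to\infty$. We obtain $\mathfrak m(1)^2\geq\mathfrak m(1)$. Since $\mathfrak m(1)=\theta/\sinh^2(\pi\gamma/2)>0$, this gives $\theta\geq\sinh^2(\pi\gamma/2)$, which is the lower bound in (2.6).
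\end{proof}

\section{Asymptotic (as $n\to\infty$) Laws for Fixed and Varying Weights}

\begin{proof}[Proof of Theorem 2.3.1]
Propositions 3.1 and 3.2 produce a limiting system along a subsequence of any given subsequence. By Lemmas 3.2 and 4.3, $F$ is of the type of $F_L$. By Lemma 4.1, the kernel $L_0$ does not depend on the subsequence, so the correlation measures converge along the full sequence. The last assertion holds because each $g_t$ is a limit of the maps $g_{N,n_N}^{-1}\circ g_{N,n}$.
\end{proof}

\begin{proof}[Proof of Theorem 2.3.3]
Given $n_\sN$ with $n_\sN/\sN\to r$, use the indices $|n-n_\sN|\leq\sN\sqrt{c_\sN}$ and the maps $g_{\sN,n}(s):=b(n/\sN)+c_\sN s$. Condition (S1) is the hypothesis, since convergence to a continuous distribution function is uniform. Condition (S2) follows from (S1) and $\sN c_\sN\to\infty$. Condition (S3) holds because $b'(r)\neq0$ and $\sqrt{c_\sN}/c_\sN\to\infty$. Condition (S4) holds because $b(r)\neq0$ in the Laurent case. The maps $g_{\sN,n_\sN}^{-1}\circ g_{\sN,n}$ are translations, so Theorem 2.3.1 gives Type I.
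\end{proof}

\begin{proof}[Proof of Theorem 2.3.2 and Corollary 2.3.1]
Put $\mathsf g_n(s):=b_n+c_ns$. Suppose first that a subsequence of $\mathsf g_n$ converges to an affine map $g$; this cannot happen under the hypothesis of the Laurent case. By monotonicity, $F_n\to F\circ g^{-1}$ along the full sequence. If $\mu$ were determinate, the polynomials would be dense in $L^2(\mu)$, by the theorem of M.~Riesz \cite{Akh}. Then $K_n\uparrow\I$, and $F_n(s)\to0$ whenever $\mu(s,\infty)>0$, while $F_n(s)=1$ otherwise. This contradicts the continuity of $F$. So (0) holds.

Otherwise, $\mathsf g_n$ leaves every compact set. Take $n_N:=N$, let $n_N^-\to\infty$ slowly enough, and take $n_N^+$ large enough. Then (S1)--(S4) hold, and Theorem 2.3.1 applies. Normalise so that $F=F_L$, and fix $t>0$. Iterating the map $N\mapsto n_N(t)$ of Proposition 3.1, we obtain indices $n_j\to\infty$ with $\mathsf g_{n_j}^{-1}\circ\mathsf g_{n_{j+1}}\to g_t$.

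\emph{Type III.} Here $c_{n_{j+1}}/c_{n_j}\to e^{-t}$ and $b_{n_{j+1}}-b_{n_j}=o(c_{n_j})$. So $M_{n_j}$ converges in probability to a finite constant $b$. Since $F_1\geq F_{n_j}$, we have $\mu(b,\infty)=0$.

\emph{Type II.} Here $c_{n_{j+1}}/c_{n_j}\to e^t$ and $b_{n_{j+1}}-b_{n_j}=o(c_{n_j})$, so $b_{n_j}/c_{n_j}\to0$. This is excluded in the Laurent case. In the polynomial case we may take $b_{n_j}=0$, and we must prove indeterminacy.

Let $u^{(j)}$ be a representative of $K_{n_j}$ whose quotient equals $i$ at the point $ic_{n_j}$. Write $u^{(j+1)}(z)=T_j(z/c_{n_j})u^{(j)}(z)$. By Lemmas 3.2 and 3.3, the $T_j$ form a normal family on $\C$. Let $U$ be a representative of $L_0$ whose quotient equals $i$ at $i$. Normalised representatives are unique up to rotations. So every limit $T$ of the $T_j$ satisfies
\[
T(x)R_1U(x)=R_2U(e^{-t}x)
\]
for some rotations $R_1,R_2$.

By (4.1), also $U(e^{-t}x)=\mathcal T(x)U(x)$, where $\mathcal T$ is entire and $\mathcal T(0)=e^{t\mathsf B}$. The quotient $U_2/U_1$ is not meromorphic at $0$. Otherwise, as in Case (III) of Lemma 4.3, $\mathsf K_\nu(2\sqrt x)$ would be a power of $x$ times an analytic function. Hence $T=R_2\mathcal TR_1^{-1}$, and the operator norm of $T_j(i/c_{n_j})$ tends to that of $e^{t\mathsf B}$.

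The eigenvalues of $\mathsf B$ are $\pm\nu/2$, and $\Re\nu<1$. If $t$ is chosen large, it follows that $|u^{(j)}(i)|^2\leq Ce^{\eta jt}$ for some $\eta<1$. In the unscaled variable, the length between $n_j$ and $n_{j+1}$ is $O(1/c_{n_j})$, by Lemma 3.3. Therefore
\[
K_{n_{j+1}}(i,-i)-K_{n_j}(i,-i)\leq C\,|u^{(j)}(i)|^2/c_{n_j},
\]
and the right-hand side is summable in $j$. Thus $\sum_k|\phi_k(i)|^2<\infty$, which is the criterion for indeterminacy \cite{Akh}.

\emph{The converse.} Type I is attained by $e^{-x^2}dx$, with $b_n=\sqrt{2n}$ and $c_n=2^{-1/2}n^{-1/6}$ \cite{TW1}. Type III is attained by $(1-x)^\nu dx$ on $(-1,1)$, with $b_n=1$ and $c_n=2/n^2$ \cite{KV}. Type II is attained by Lemma A.1, with $b_n=0$ and $c_n=n$. In all three cases, $\mathsf g_n^{-1}\circ\mathsf g_{n+1}$ tends to the identity, so $\|F_{n+1}-F_n\|\to0$.

The corollary follows, since its hypotheses exclude (0), (II) and (III).
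\end{proof}

\section*{Appendix: Measures Attaining the Laws of Type II}

\begin{stmt}{Lemma A.1}
For each pair $(\nu,\theta)$ satisfying (2.6), there is a measure $\mu$, with infinite support and finite moments, such that $F_n(ns)\to F_L(s)$ for all $s$, where $L$ is the kernel of Type II. The function $F_L$, extended by zero, is a continuous distribution function.
\end{stmt}
\begin{proof}
The measure comes from a discretisation of Bessel's equation, with a suitable Nevanlinna parameter. Put $\ch v:=\cosh(\nu v/2)$ and $\sh v:=\frac2\nu\sinh(\nu v/2)$. Throughout, limits are understood when $\nu=0$.

\emph{Step 1: the boundary data.} As $v\to-\infty$, the function $\mathsf K_\nu(2e^{v/2})$ has the leading part
\[
k(v):=\tfrac12\bigl(\Gamma(\nu)e^{-\nu v/2}+\Gamma(-\nu)e^{\nu v/2}\bigr).
\]
This function is real, and $k'^2-\nu^2k^2/4=\kappa^2:=\pi\nu/(4\sin\pi\nu)>0$. So $k(v)=\pm\kappa\sh(v-v_0)$ for some real $v_0$. Set
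\[
\beta:=\frac{\theta\nu}{\sin\pi\nu}>0,\qquad X(v):=\ch(v-v_0)+i\beta\sh(v-v_0).
\]
The quantity $\Im(X'\bar X)$ depends only on $y=\Im v$, and it equals
\[
\cos^2\tfrac{\nu y}2\,\Bigl(1-\tfrac{2\beta}\nu\tan\tfrac{\nu y}2\Bigr)\Bigl(\beta+\tfrac\nu2\tan\tfrac{\nu y}2\Bigr).
\]
The last two factors are monotone on $[0,\pi]$ and positive at $y=0$. At $y=\pi$, they equal $1-\theta/\cos^2(\pi\nu/2)$ and $\frac{\nu}{\sin\pi\nu}(\theta+\sin^2(\pi\nu/2))$. So, by (2.6), $\Im(X'\bar X)\geq0$ for $0\leq y\leq\pi$. Its value at $y=0$ is $\beta$.

\emph{Step 2: the measure.} Fix an integer $k_0\geq10+|\nu|$. Put $t_k:=\log k$ and $\mathfrak n:=\sum_{k\geq k_0}k^{-2}\delta_{t_k}$, and consider the equation
\begin{equation}
y''=\tfrac{\nu^2}4\,y+z\,y\,\mathfrak n.\tag{A.1}
\end{equation}
Let $\psi(t,z)$ be the solution with $\psi=1$ and $\psi'=0$ at $t_{k_0}-$. Since $\sh(t_{k+1}-t_k)>0$, the polynomials $\psi(t_k,z)/k$ satisfy the recurrence of a Jacobi matrix.

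Write a solution as $y=c_1\ch t+c_2\sh t$, with $y'=c_1\ch't+c_2\sh't$. Then (A.1) becomes $dc=z\J hh^Tc\,d\mathfrak n$, where $h=(\ch t,\sh t)$. Since $\Re\nu<1$, we have $\int|h|^2d\mathfrak n<\infty$, so $c(+\infty)$ exists and may be prescribed. For $\Im z>0$, let $\chi(t,z)$ be the solution whose value $c(+\infty)$ is the coefficient vector of $t\mapsto X(\log z-t)$.

We have $d\Im(\chi'\bar\chi)=\Im z\,|\chi|^2d\mathfrak n$. By Step 1, the limit of $\Im(\chi'\bar\chi)$ at $+\infty$ is non-positive. So $-\chi'/\chi$ is a Herglotz function of $z$ at every $t$. Thus $G(z):=(\chi/\chi')(t_{k_0}-,z)$ is given, to every depth, by the continued fraction of the Jacobi matrix with a Herglotz remainder. By the Hamburger--Nevanlinna theorem \cite{Akh}, $G(z)=\int(x-z)^{-1}d\mu(x)$, where $\mu$ has finite moments and the polynomials $\psi(t_k,\cdot)/k$ are orthonormal in $L^2(\mu)$.

For $z=x>0$, we have $\Im(\chi'\bar\chi)=-\beta$ for all $t$. So $G$ continues analytically across $(0,\infty)$, and $\mu$ has there the density
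\[
w(x)=\frac{\beta}{\pi|W(x)|^2},\qquad W:=\psi\chi'-\psi'\chi.
\]

\emph{Step 3: an a priori bound.} There is a constant $C_1$ such that
\begin{equation}
0<\psi(t',x)\leq e^2e^{2(t'-t)}\psi(t,x)\qquad\text{whenever }t_{k_0}\leq t'\leq t\text{ and }x\geq C_1e^t.\tag{A.2}
\end{equation}
Indeed, at each atom $t_k\leq t$, the ratio $\psi'/\psi$ jumps by $xk^{-2}\geq C_1/k$. On the following interval, whose length is at most $1/k$, it stays non-negative if $C_1$ is large. So $\psi$ is positive and non-decreasing up to $t$. If $t-1\geq t_{k_0}$, Taylor's formula then gives
\[
\psi(t,x)\geq c\,xe^{-t}\psi(t-1,x)-\tfrac18|\nu|^2\psi(t,x),
\]
with an absolute constant $c>0$. For large $C_1$, this yields $\psi(t-1,x)\leq e^{-2}\psi(t,x)$. Iteration gives (A.2).

\emph{Step 4: the scaling limit.} Put $z=ns$ and $t=\log n+r$, where $n\to\infty$ through real values and $s$ stays in a compact subset of $(0,\infty)$. The measure $n\mathfrak n$ converges weakly, in the variable $r$, to $e^{-r}dr$. Its tail beyond $r$ is $O(e^{-r})$, uniformly in $n$. The data for $\chi$ at $+\infty$ are those of $X(\log s-r)$. So $\chi$ converges, together with its derivative, to the solution $\chi_\infty$ of $y''=(\nu^2/4+se^{-r})y$ with these data.

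Normalise $\psi$ so that $(\psi,\psi')$ is a unit vector at $r=0$. By (A.2), every limit of $\psi$ is non-negative and bounded as $r\to-\infty$. It is therefore a positive multiple of $\mathsf K_\nu(2\sqrt{se^{-r}})$. The Wronskian of this function with $\chi_\infty$, evaluated at $r=+\infty$, has modulus $\kappa$. Since $\beta/(\pi\kappa^2)=4\theta/\pi^2$, it follows that
\begin{equation}
\psi(\log n+r,ns)\sqrt{w(ns)}\to\frac{2\sqrt\theta}\pi\,\mathsf K_\nu(2\sqrt{se^{-r}}),\tag{A.3}
\end{equation}
locally uniformly in $r$ and $s$.

For integers $n$, we have $K_{n-k_0}(x,y)=\sum_{k_0\leq k<n}k^{-2}\psi(t_k,x)\psi(t_k,y)$. By (A.2) and (A.3),
\[
nK_{n-k_0}(ns,ns')\sqrt{w(ns)w(ns')}\to L(s,s')
\]
locally uniformly on $(0,\infty)^2$. For $x\geq C_1n$, apply (A.3) at the scale $x/C_1$, and then apply (A.2). This gives $\psi(t_k,x)^2w(x)\leq C(k/x)^4$ for $k<n$. Hence $\tau_{n-k_0}(ns,\infty)\leq Cs^{-3}$ for $s\geq C_1$. The Fredholm determinants therefore converge for every $s>0$, and the shift by $k_0$ is immaterial.

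Finally, $L(x,x)\sim c/x$ as $x\downarrow0$, so $F_L(s)\leq\exp(-\int_s^\infty L(x,x)\,dx)\to0$ as $s\downarrow0$. Thus $F_L$ is a continuous distribution function, and the convergence holds for $s\leq0$ as well.
\end{proof}

\end{document}
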